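\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dv}{div}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\numberwithin{equation}{section}

\title{Diophantine sets over function fields of curves over $\ol{\F}_p$}
\author{Claude}
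\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Davis--Putnam--Robinson--Matiyasevich theorem identifies the Diophantine subsets of $\Z^r$ with the listable ones. We prove its analogue for the function field $K$ of any curve over the algebraic closure of a finite field: a subset of $K^r$ is Diophantine if and only if it is listable and stable under a power of the Frobenius automorphism. In particular, $\ol{\F}_p[t]$ is Diophantine in $\ol{\F}_p(t)$, in contrast with Koll\'ar's theorem that $\mathbb{C}[t]$ is not Diophantine in $\mathbb{C}(t)$. The proof uses descent on a family of twists of a supersingular elliptic curve, whose rational points are supplied by Tate's theorem on homomorphisms of abelian varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $R$ be a commutative ring. A subset $X \subseteq R^r$ is called Diophantine if there are polynomials $G_1,\dots,G_m$ with coefficients in $R$ such that
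\begin{gather}\label{eqDioph}
X = \{x \in R^r : G_1(x,y) = \dots = G_m(x,y) = 0 \textrm{ for some } y \in R^s\}.
\end{gather}
For $R = \Z$, the theorem of Davis--Putnam--Robinson \cite{DPR61} and Matiyasevich \cite{Mat70} says that the Diophantine sets are exactly the listable (that is, recursively enumerable) sets. It is a long-standing problem to describe the Diophantine sets when $R$ is the function field of a curve over a field $k$. The basic test case is whether $k[t]$ is Diophantine in $k(t)$. Geometrically, one asks for a morphism of finite type $Y \to \mathbb{A}^2_k$ which has a rational section over the graph of a rational function exactly when that function is a polynomial.

The answer depends on $k$. Koll\'ar \cite[Corollary 1]{Kol08} showed that it is negative when $k$ is an uncountable large field of characteristic zero, for instance $\mathbb{C}$. Building on his work, Pasten \cite{Pas22} showed that there is no bound on the number of existential quantifiers needed to define a Diophantine subset of $\mathbb{C}(t)$.

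In characteristic $p$, Demeyer \cite{Dem07} determined the Diophantine sets over the polynomial ring $k[t]$ when $k$ is finite, and also when $k$ is a recursive infinite algebraic extension of $\F_p$. The fraction fields have proved much harder. Hilbert's tenth problem is undecidable over $\F_q(t)$ by Pheidas \cite{Phe91} and Videla \cite{Vid94}, and over every function field of characteristic $p$ which does not contain $\ol{\F}_p$ by Eisentr\"ager--Shlapentokh \cite{ES17}. These results interpret arithmetic in a value group, and do not define the polynomial ring. Indeed, \cite{Pas22} discusses conjectures which would imply that $\F_p[t]$ is not Diophantine in $\F_p(t)$. For global fields the picture changed with OpenAI's recent preprint on Hilbert's tenth problem over $\Q$ \cite{OAI26}. It has been followed by existential definitions of $\Z$ in $\Q$ (see \cite{Sun26}), and by the work of Pasten--Vidaux \cite{PV26} on Diophantine sets over global function fields; see also \cite{Exi26}. We do not rely on any of these preprints.

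This paper concerns the constant field $\ol{\F}_p$. Results over finite constant fields do not pass to this case, since an equation over $\F_q(t)$ can acquire new solutions when the constants are extended. Moreover, function fields of curves over $\ol{\F}_p$ have trivial Brauer group, so the norm forms and quadratic forms ordinarily used to express integrality carry no information. We nevertheless obtain a complete description of the Diophantine sets.

Such a function field can be written as $K = K_0 \otimes_{\F_q} \ol{\F}_p$, with $K_0$ a global function field. Let $\sigma$ be the automorphism of $K$ which fixes $K_0$ and raises constants to the $q$-th power. Some power of $\sigma$ fixes the coefficients in \eqref{eqDioph}, and therefore preserves $X$. Apart from listability, this is the only restriction.

\begin{thm}[Theorem \ref{thmMain}]\label{thmMainIntro}
Let $p$ be any prime, and let $K$ be the function field of a curve over $\ol{\F}_p$. A subset $X \subseteq K^r$ is Diophantine if and only if it is listable and $\sigma^N(X) = X$ for some $N \ge 1$.
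\end{thm}

It follows that all rings of $S$-integers and all valuation rings of $K$ are Diophantine, as are all subfields containing the constants (corollary \ref{corExamples}). It also follows that the number of quantifiers needed to define a Diophantine subset of $K^r$ is bounded (corollary \ref{corUniversal}). The main step is the test case above, which we prove in a somewhat more general form.

\begin{thm}[A special case of theorem \ref{thmPoly}]\label{thmPolyIntro}
For every algebraically closed field $k$ of characteristic $p$, the ring $\ol{\F}_p[t]$ is Diophantine in $k(t)$. In particular, it is Diophantine in $\ol{\F}_p(t)$.
\end{thm}

We outline the proof for odd $p$. Let $y^2 = x(x-1)(x-\lambda)$ be a supersingular elliptic curve $E$. On its quadratic twist by a function $w$, the coordinate $x$ has even order wherever $w$ does. This gives a Diophantine condition on a pair $(u,w)$ which confines the places where $u$ has odd order. The difficulty is to produce enough points on the twist for the condition to hold whenever it should. We take $w$ to be an additive polynomial plus a constant. The associated elliptic surface is then dominated by a product of two supersingular curves, and Tate's theorem \cite{Tat66} produces every point we need (proposition \ref{propPoints}).

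Any finite subset of $\ol{\F}_p$ lies in the zero set of such a $w$, and after a change of coordinate any two disjoint finite subsets lie in different fibers of one. The first fact gives a Diophantine upper bound for the degree of a rational function. The second lets us impose integrality at all points of a variable finite field at once. Together they determine a finite field containing all the finite poles of the function, and then exclude those poles.

Several of the ingredients have a history. Twists of supersingular elliptic curves by supersingular covers were introduced by Tate--Shafarevich \cite{TS67}, and fiber products of Artin--Schreier curves were used to construct supersingular curves by van der Geer--van der Vlugt \cite{GV95}. The parity of valuations of points on elliptic curves appears in the work of Pheidas \cite{Phe00} and Cornelissen--Zahidi \cite{CZ07} on undecidability. The plan of combining a parity condition on poles with a height estimate at five points is that of \cite{OAI26}. Lemma \ref{lemVertical} is a form of Shlapentokh's weak vertical method \cite{Shl07}.

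\subsection*{Structure of the paper}
Section 2 states the results on Diophantine sets that we use. Section 3 contains the geometric input, namely the construction of points on twists of $E$. Section 4 uses these points to express integrality at a variable finite set of places. Section 5 proves two estimates, one for the degree of a function and one for its field of definition. Section 6 defines the polynomial ring, and section 7 deduces theorem \ref{thmMainIntro}.

\subsection*{Notation and conventions}
Throughout, $k$ is an algebraically closed field of characteristic $p > 0$, and $\F = \ol{\F}_p$ is the algebraic closure of the prime field in $k$. The letters $q$, $Q$ and $Q_i$ denote powers of $p$, and $\N = \{0,1,2,\dots\}$. We put $\ell = 2$ if $p$ is odd and $\ell = 3$ if $p = 2$, so that $\ell \mid p+1$.

We let $K$ be the function field of a smooth, projective, connected curve of genus $g$ over $k$. A place of $K$ is a closed point $P$ of this curve. Its normalized valuation is $v_P$, and the value of $f \in K$ at $P$ is $f(P) \in k \cup \{\infty\}$. The degree of a non-constant $f \in K$ is $h(f) = [K:k(f)]$.

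We fix a non-constant $t \in K$ whose degree $n = h(t)$ is prime to $p\ell$. Such elements exist, since by Riemann--Roch there is a function with a single pole of any sufficiently large order. Then $K/k(t)$ is separable and $t \notin K^p$. A place $P$ is finite if $t(P) \neq \infty$, and in that case its ramification index is $v_P(t - t(P))$. A branch point is an element of $k$ over which some place is ramified, and $\beta$ denotes the number of branch points.

A computable presentation of a countably infinite ring is a bijection with $\N$ under which the ring operations are computable. A subset is listable, for a given presentation, if it corresponds to a recursively enumerable set.

\section{Preliminaries on Diophantine sets}
Unless we say otherwise, Diophantine means Diophantine over $K$. Diophantine sets are closed under finite unions, finite intersections, products and projections. The condition $x \neq 0$ is Diophantine, so rational expressions may be substituted into Diophantine conditions. If a subring $R \subseteq K$ is Diophantine, then every set which is Diophantine over $R$ is Diophantine over $K$. We use these facts without further comment.

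\begin{lem}\label{lemConstants}
The subfield $k \subset K$ is Diophantine.
\end{lem}
\begin{proof}
Choose $N$ prime to $p$ such that the Fermat curve of degree $N$ has genus greater than $g$. The target of a non-constant morphism of smooth projective curves over $k$ has genus at most that of the source. Hence $x \in k$ if and only if $x^N + y^N = 1$ for some $y \in K$.
\end{proof}

\begin{prop}[{\cite[Section 5]{ES17}}]\label{propFrob}
The set $\Phi = \{(x, x^{p^s}) : x \in K,\ s \in \N\}$ is Diophantine.
\end{prop}

In particular, the set of all $t^Q$ is Diophantine. We will always represent $Q$ by $t^Q$. Thus a relation among elements of $K$ and powers $Q_1,\dots,Q_r$ of $p$ is called Diophantine if it becomes so on replacing each $Q_i$ by $t^{Q_i}$. A standard argument lets us apply the same power of Frobenius to several elements.

\begin{lem}\label{lemSync}
The relation $y = x^Q$ on triples $(x,y,Q)$ is Diophantine.
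\end{lem}
\begin{proof}
Put $x' = x^p + t$ and $y' = y^p + t^Q$. We claim that $y = x^Q$ if and only if the pairs
\begin{gather*}
(x',\, y'), \qquad (tx',\, t^Q y'), \qquad ((t+1)x',\, (t^Q+1)y')
\end{gather*}
all lie in $\Phi$. The forward implication is clear. Conversely, suppose that they lie in $\Phi$, with respective exponents $Q_0$, $Q_1$, $Q_2$. The element $x'$ is not a $p$-th power, so it is non-constant, and
\begin{gather*}
t^{Q - Q_1} = (x')^{Q_1 - Q_0}, \qquad (t+1)^{Q - Q_2} = (x')^{Q_2 - Q_0}.
\end{gather*}
The nonzero divisor $\dv(x')$ cannot be a rational multiple of both $\dv(t)$ and $\dv(t+1)$. Thus $Q_i = Q_0$ for some $i \in \{1,2\}$, and the corresponding equation gives $Q = Q_0$. Therefore $y' = (x')^Q$, which says that $y = x^Q$.
\end{proof}

For $a, b \in \N$, write $a \mid_p b$ if $b = p^s a$ for some $s \in \N$. Pheidas showed that multiplication has a positive existential definition in terms of addition and this relation. Together with the Davis--Putnam--Robinson--Matiyasevich theorem, this gives the following.

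\begin{prop}[{\cite{Phe87}, \cite{Mat70}}]\label{propPheidas}
Every listable subset of $\N^r$ is defined by a positive existential formula in the structure $(\N; 0, 1, +, \mid_p)$.
\end{prop}

The next result is needed only in section 7.

\begin{prop}[{\cite{Dem07}}]\label{propDemeyer}
For a finite field $\F_q$, every listable subset of $\F_q[t]^r$ is Diophantine over $\F_q[t]$.
\end{prop}

\section{Twists of a supersingular elliptic curve}
In this section all curves and abelian varieties are over $\F$. An abelian variety is supersingular if it is isogenous to a product of supersingular elliptic curves, and a smooth projective curve is supersingular if its Jacobian is. Quotients of supersingular abelian varieties are supersingular.

Two supersingular abelian varieties $A$, $B$ have models over a common finite field whose Frobenius acts on both Tate modules by the same scalar. Tate's theorem \cite{Tat66} therefore gives
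\begin{gather}\label{eqTate}
\Hom(A,B) \otimes_\Z \Z_\ell \xrightarrow{\sim} \Hom_{\Z_\ell}(T_\ell A, T_\ell B).
\end{gather}

\subsection{Some Artin--Schreier curves}
\begin{defn}
An element $w \in \F(t)$ is of \textbf{additive type} if $w = L(\xi) + c$, where $\F(\xi) = \F(t)$, $c \in \F$, and $L$ is a separable additive polynomial over $\F$ of degree greater than one.
\end{defn}

Such a function has simple zeros, and a single pole whose order is a power of $p$. Let $C_w \to \mathbb{P}^1$ be the smooth projective cyclic cover defined by $\rho^\ell = w$. It is totally ramified over the zeros and the pole of $w$, and unramified elsewhere. Its genus is $(\ell-1)(\deg L - 1)/2 > 0$.

\begin{lem}\label{lemSupersingular}
If $w$ is of additive type, then $C_w$ is supersingular.
\end{lem}
\begin{proof}
The elementary abelian $p$-group $V = \ker L$ acts on $C_w$ by translating $\xi$. Every character of $V$ is trivial on some subgroup $V'$ of index $p$. Decomposing the rational Tate module under $V$, we see that the Jacobian of $C_w$ is generated by the images of the Jacobians of the curves $C_w/V'$. It thus suffices to treat these quotients.

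The polynomial $\eta = \prod_{a \in V'}(\xi - a)$ is additive in $\xi$, and $L(\xi) = a_1 \eta^p + a_0 \eta$ for some $a_0, a_1 \in \F^\times$. So $C_w/V'$ is given by $a_1 \eta^p + a_0 \eta + c = \rho^\ell$. After translating $\eta$ and rescaling both variables, this equation becomes $\eta^p + \eta = \rho^\ell$. As $\ell \mid p+1$, the curve is dominated by the Hermitian curve $\eta^p + \eta = \rho^{p+1}$. The latter has genus $p(p-1)/2$ and has $p^3+1$ points over $\F_{p^2}$. Its Frobenius eigenvalues over that field are therefore all equal to $-p$, so it is supersingular by \cite{Tat66}.
\end{proof}

\subsection{Descent}
If $p$ is odd, choose $\lambda \in \F$ such that the Legendre curve with parameter $\lambda$ is supersingular, and put $\gamma(x) = x(x-1)(x-\lambda)$. If $p = 2$, put $\gamma(x) = x(x+1)$. In both cases $\deg \gamma$ is prime to $\ell$, and
\begin{gather*}
E: \ y^\ell = \gamma(x)
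\end{gather*}
is a supersingular elliptic curve, with origin its unique point $O$ at infinity.

\begin{defn}\label{defnPrec}
For $u, w \in K^\times$, we write $u \preceq w$ if there are $x, y, s \in K^\times$ and $0 \le j < \ell$ such that
\begin{gather*}
w y^\ell = \gamma(x), \qquad x = u w^j s^\ell.
\end{gather*}
\end{defn}

This is a Diophantine relation. It has the following local consequence.

\begin{lem}\label{lemLocal}
If $u \preceq w$ and $P$ is a place with $\ell \mid v_P(w)$, then $\ell \mid v_P(u)$.
\end{lem}
\begin{proof}
The first equation gives $\ell \mid v_P(\gamma(x))$. If $v_P(x) > 0$ then $v_P(\gamma(x)) = v_P(x)$, and if $v_P(x) < 0$ then $v_P(\gamma(x)) = \deg(\gamma)\, v_P(x)$. So $\ell \mid v_P(x)$ in all cases, and the second equation gives the claim.
\end{proof}

For twists of additive type, the local condition is also sufficient.

\begin{prop}\label{propPoints}
Let $w \in \F(t)$ be of additive type. Let $u \in \F(t)^\times$ have order divisible by $\ell$ at every point of $\mathbb{P}^1(\F)$ which is neither a zero nor a pole of $w$. Then $u \preceq w$.
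\end{prop}
\begin{proof}
Write $C = C_w$, $J = \Pic^0(C)$ and $E' = \Pic^0(E)$. Fix a primitive $\ell$-th root of unity $\zeta \in \F$. Let $\tau_C$ and $\tau_E$ be the automorphisms of $C$ and $E$ which multiply $\rho$ and $y$, respectively, by $\zeta$. Both have rational quotient, so pullback by them makes $J$ and $E'$ into modules over
\begin{gather*}
\mc{O} = \Z[T]/(1 + T + \dots + T^{\ell-1}).
\end{gather*}
The ring $\mc{O}_\ell = \mc{O} \otimes_\Z \Z_\ell$ is a discrete valuation ring, with uniformizer $\varpi = 1 - T$ and residue field $\F_\ell$.

Our hypothesis on $u$, together with the ramification of $C \to \mathbb{P}^1$, shows that $\dv_C(u) = \ell D$ for some divisor $D$ of degree zero. This divisor is $\tau_C$-invariant, so its class $\delta$ lies in $J[\varpi]$. Likewise $\dv_E(x) = \ell D_0$, where $D_0 = (0,0) - O$, and the class $\epsilon$ of $D_0$ is a nonzero element of $E'[\varpi]$.

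We first find a nonzero $\mc{O}$-linear homomorphism $\alpha: E' \to J$ with $\alpha(\epsilon) = \delta$. By lemma \ref{lemSupersingular}, the isomorphism \eqref{eqTate} applies to $E'$ and $J$. Since $\Z_\ell$ is flat over $\Z$, it restricts to an isomorphism
\begin{gather*}
\Hom_{\mc{O}}(E', J) \otimes_\Z \Z_\ell \xrightarrow{\sim} \Hom_{\mc{O}_\ell}(T_\ell E', T_\ell J).
\end{gather*}
Both Tate modules are nonzero and free over $\mc{O}_\ell$. For $A = E'$ or $J$, we have a functorial identification $A[\varpi] \cong T_\ell A / \varpi T_\ell A$. It follows that $\Hom_{\mc{O}}(E',J)$ is infinite, and surjects onto the finite group $\Hom(E'[\varpi], J[\varpi])$. The desired $\alpha$ therefore exists.

Let $P_\infty \in C$ be the point over the pole of $w$. By the Albanese property of the Jacobian and duality, $\phi \mapsto \phi^*$ is a bijection from the morphisms $\phi: C \to E$ with $\phi(P_\infty) = O$ to $\Hom(E',J)$. Let $\phi$ correspond to $\alpha$. It is non-constant, as $\alpha \neq 0$. The morphisms $\phi \circ \tau_C$ and $\tau_E \circ \phi$ send $P_\infty$ to $O$, and they induce the same map on $\Pic^0$ because $\alpha$ is $\mc{O}$-linear. Hence they are equal. Consequently
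\begin{gather*}
\phi^* x = x_0, \qquad \phi^* y = \rho\, y_0
\end{gather*}
for some $x_0, y_0 \in \F(t)^\times$, and these satisfy $w y_0^\ell = \gamma(x_0)$.

Finally, $\dv_C(x_0/u) = \ell(\phi^* D_0 - D)$, and $\phi^* D_0 - D$ is principal because $\alpha(\epsilon) = \delta$. As $\F$ is algebraically closed, $x_0/u$ is an $\ell$-th power in $\F(C) = \F(t)(w^{1/\ell})$. By Kummer theory, $x_0/u = w^j s^\ell$ for some $0 \le j < \ell$ and $s \in \F(t)^\times$.
\end{proof}

\begin{exmp}\label{exmpSupport}
For $Q > 1$, the polynomial $t^Q - t$ is of additive type. Thus $u \preceq t^Q - t$ for every nonzero $u \in \F[t]$ whose roots lie in $\F_Q$. Conversely, if $u \in K^\times$ and $u \preceq t^Q - t$, then $\ell \mid v_P(u)$ at all places $P$ with $t(P) \notin \F_Q \cup \{\infty\}$.
\end{exmp}

\begin{rem}
Proposition \ref{propPoints} is an instance of the relation, due to Artin--Tate \cite{Tat66b}, between divisors on a fibered surface and the Tate--Shafarevich group of its generic fiber. The twist $wy^\ell = \gamma(x)$ is the generic fiber of a surface dominated by $C_w \times E$, and the second $\ell$-adic cohomology of this product is spanned by divisor classes.
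\end{rem}

\section{Integrality at finite sets of places}
Example \ref{exmpSupport} constrains a function away from a given finite set. We now constrain it on a given finite set, by placing its zeros and poles in one fiber of a function of additive type and the finite set in another.

\subsection{Separating divisors}
\begin{defn}\label{defnPerp}
Let $u_0, u_1 \in K^\times$ and $b \in k$. We write $u_0 \perp_b u_1$ if there are $a \in k$, $\xi' \in K$, $w \in K - \{0,1\}$ and $0 \le j_0, j_1 < \ell$ such that, with $\xi = a/(t-b)$,
\begin{gather*}
(\xi, \xi') \in \Phi, \qquad w^p - w = \xi' - \xi, \qquad u_i (t-b)^{j_i} \preceq w - i \quad (i = 0,1).
\end{gather*}
We write $u_0 \perp u_1$ if $u_0 \perp_b u_1$ for two distinct values of $b \in k$.
\end{defn}

The relation $\perp$ is Diophantine, by lemma \ref{lemConstants} and proposition \ref{propFrob}.

\begin{prop}\label{propPerp}
The following hold.
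\begin{enumerate}[(i)]
\item If $u_0 \perp u_1$ and $P$ is a finite place, then $\ell$ divides $v_P(u_0)$ or $v_P(u_1)$.
\item Let $u_0, u_1 \in \F(t)^\times$, and let $\Sigma_i \subset \F$ be the set of finite zeros and poles of $u_i$. If $\Sigma_0$ and $\Sigma_1$ are disjoint, then $u_0 \perp u_1$.
\end{enumerate}
\end{prop}
\begin{proof}
For (i), one of the two values of $b$ differs from $t(P)$. For this value, $t - b$ is a unit at $P$, so $\xi$ and $\xi'$ are integral at $P$. Then $w$ is integral at $P$, since it satisfies a monic equation with integral coefficients. Hence $w - i$ is a unit at $P$ for some $i \in \{0,1\}$, and lemma \ref{lemLocal} gives $\ell \mid v_P(u_i)$.

For (ii), let $\Sigma = \Sigma_0 \cup \Sigma_1$. The rational functions $1/(c - B)$ of a variable $B$, for $c \in \Sigma$, are linearly independent. They have only finitely many nontrivial $\F_p$-linear combinations, and each of these has finitely many zeros. So for all but finitely many $b \in \F - \Sigma$, the elements $1/(c-b)$ are linearly independent over $\F_p$. It suffices to show that $u_0 \perp_b u_1$ for every such $b$.

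Choose $Q > p$ such that $\F_Q$ strictly contains the $\F_p$-span of these elements. Since the trace pairing is nondegenerate, there is a nonzero $a \in \F_Q$ with
\begin{gather*}
\Tr_{\F_Q/\F_p}\left(\frac{a}{c-b}\right) = i \quad \textrm{for all } c \in \Sigma_i, \qquad i = 0,1.
\end{gather*}
Put $\xi = a/(t-b)$, $\xi' = \xi^Q$, and
\begin{gather*}
w = \xi + \xi^p + \xi^{p^2} + \dots + \xi^{Q/p}.
\end{gather*}
Then $w^p - w = \xi' - \xi$. For $i = 0, 1$, the function $w - i$ is of additive type, vanishes on $\Sigma_i$, and has its pole at $t = b$. Choose $j_i$ so that the order of $u_i(t-b)^{j_i}$ at $t = \infty$ is divisible by $\ell$. The finite zeros and poles of this function lie in $\Sigma_i \cup \{b\}$, so $u_i(t-b)^{j_i} \preceq w - i$ by proposition \ref{propPoints}.
\end{proof}

For $f, m \in K$, let $\Int(f,m)$ be the Diophantine condition that $m$ and $1 + m f^{\ell n}$ are nonzero and
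\begin{gather*}
m \perp 1 + m f^{\ell n}.
\end{gather*}

\begin{cor}\label{corInt}
Let $m \in \F[t]$ be non-constant and without multiple roots.
\begin{enumerate}[(i)]
\item Suppose that $f \in K$ satisfies $\Int(f,m)$. Then $v_P(f) \ge 0$ at every place $P$ which lies over a root of $m$ and has ramification index prime to $\ell$. There is at least one such place over each root.
\item Every $f \in \F[t]$ satisfies $\Int(f,m)$.
\end{enumerate}
\end{cor}
\begin{proof}
For $P$ as in (i), the integer $v_P(m)$ is the ramification index, so it is at most $n$ and prime to $\ell$. If $v_P(f) < 0$, then $v_P(m f^{\ell n}) \le n - \ell n < 0$, and therefore
\begin{gather*}
v_P(1 + m f^{\ell n}) \equiv v_P(m) \not\equiv 0 \pmod{\ell}.
\end{gather*}
This contradicts proposition \ref{propPerp}(i). The ramification indices over a given root sum to $n$, so one of them is prime to $\ell$.

In (ii), the polynomial $1 + m f^{\ell n}$ takes the value $1$ at each root of $m$, so proposition \ref{propPerp}(ii) applies.
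\end{proof}

\subsection{Arithmetic of the exponents}
The usual interpretation of arithmetic in a value group (\cite{Phe91}, \cite[Section 2]{ES17}) now allows us to impose any listable condition on powers of $p$.

\begin{prop}\label{propExponents}
If $A \subseteq \N^r$ is listable, then the relation $(Q_1,\dots,Q_r) \in A$ on powers of $p$ is Diophantine.
\end{prop}
\begin{proof}
Choose $c \in \F$ which is not a branch point, put $t_0 = t - c$, and let $P$ be a place over $c$. Thus $v_P(t_0) = 1$. The set $\mc{N} = \{x \in K^\times : \Int(x,t_0)\}$ is Diophantine. By corollary \ref{corInt}, we have maps
\begin{gather*}
\N \to \mc{N}, \ \ a \mapsto t_0^a, \qquad\qquad v_P: \mc{N} \to \N,
\end{gather*}
whose composite is the identity of $\N$. Regard addition and multiplication as ternary relations. Both maps are then homomorphisms between the structures $(\N; 0, 1, +, \mid_p)$ and $(\mc{N}; 1, t_0, \times, \Phi)$, and so they preserve the truth of positive existential formulas.

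Let $\varphi$ be a positive existential formula defining $A$, as in proposition \ref{propPheidas}. Interpreted in $\mc{N}$, it defines a Diophantine set $A^* \subseteq K^r$. By the previous paragraph, $(a_1,\dots,a_r) \in A$ if and only if $(t_0^{a_1},\dots,t_0^{a_r}) \in A^*$. We conclude by lemma \ref{lemSync}, which defines $t_0^{Q_i}$ in terms of $t^{Q_i}$.
\end{proof}

\section{Degrees and fields of definition}
The two lemmas of this section turn the local conditions above into global ones. We fix five distinct elements $c_1,\dots,c_5 \in \F$, and put
\begin{gather*}
H(Q) = 4g + 2n(Q+1).
\end{gather*}

\begin{lem}\label{lemHeight}
Let $z \in K - K^p$ and $Q > 1$. If $z - c_i \preceq t^Q - t$ for $1 \le i \le 5$, then $h(z) \le H(Q)$.
\end{lem}
\begin{proof}
Write $h = h(z)$. There are at most $n(Q+1)$ places over $\F_Q \cup \{\infty\}$. By lemma \ref{lemLocal}, every other zero of $z - c_i$ has multiplicity at least $\ell \ge 2$. The five fibers $z^{-1}(c_i)$ thus contain at most $n(Q+1) + 5h/2$ places in total. As $z \notin K^p$, the extension $K/k(z)$ is separable, and the Riemann--Hurwitz formula gives
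\begin{gather*}
2g - 2 \ \ge\ -2h + \sum_{i=1}^5 \left(h - \# z^{-1}(c_i)\right) \ \ge\ \frac{h}{2} - n(Q+1).
\end{gather*}
The bound follows.
\end{proof}

\begin{lem}\label{lemVertical}
Let $z \in K$ be non-constant, with $h(z) \le H$, and let $Q \ge 16(H + n + \beta)^4$. Suppose that $z(P) \in \F_Q$ for every unramified place $P$ with $t(P) \in \F_Q$. Then $z$ is a quotient of two polynomials in $\F_Q[t]$ of degree at most $H$.
\end{lem}
\begin{proof}
Put $d = H + n + \beta$. Let $G \in k[T,Z]$ be the irreducible polynomial with $G(t,z) = 0$, scaled so that one of its coefficients is $1$. Then
\begin{gather*}
\nu := \deg_Z G = [k(t,z):k(t)] \le n, \qquad \deg_T G = [k(t,z):k(z)] \le H,
\end{gather*}
so the total degree of $G$ is at most $d$.

As a polynomial in $Z$, $G$ is separable. Its leading coefficient and its discriminant are thus nonzero polynomials in $T$, of degrees at most $H$ and $(2\nu - 2)H$. Discarding their roots and the branch points leaves at least $Q - 2nH - \beta \ge Q - d^2$ elements $a \in \F_Q$. For each of these, $G(a,Z)$ has $\nu$ distinct roots. Every point of the plane curve $G = 0$ is the center of a place of $K$, so each root is of the form $z(P)$ with $t(P) = a$. By hypothesis it lies in $\F_Q$. Hence $G$ has at least $\nu(Q - d^2)$ zeros in $\F_Q^2$.

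Let $G'$ be obtained by raising the coefficients of $G$ to the $Q$-th power. It is irreducible and vanishes at all these zeros, of which there are more than $d^2$. By B\'ezout's theorem and our normalization, $G' = G$. So $G$ is an absolutely irreducible polynomial over $\F_Q$, and the Weil bound for affine plane curves \cite[Theorem 5.4.1]{FJ08} yields
\begin{gather*}
\nu(Q - d^2) \le Q + 1 + d^2 \sqrt{Q}.
\end{gather*}
Since $\sqrt{Q} \ge 4d^2$, we have $d^2\sqrt{Q} \le Q/4$ and $2d^2 + 1 \le Q/4$. The inequality therefore forces $\nu = 1$, and solving $G(t,z) = 0$ for $z$ proves the claim.
\end{proof}

\section{The polynomial ring}
We can now prove the following theorem. Its case $K = k(t)$ contains theorem \ref{thmPolyIntro}.

\begin{thm}\label{thmPoly}
Let $K$ be the function field of a curve over an algebraically closed field of characteristic $p$, and let $t \in K$ be non-constant of degree prime to $p\ell$. Then $\F[t]$ is Diophantine in $K$, and so is $\F_q[t]$ for every finite subfield $\F_q \subset \F$.
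\end{thm}
\begin{proof}
For $f \in K$, put $z = t + f^p$, so that $z \notin K^p$. Let $X$ be the set of $f \in K$ for which there exist $Q_1, Q_2, Q_3 > 1$ satisfying the following conditions, where $H = H(Q_1)$:
\begin{enumerate}[(a)]
\item $Q_2 \ge 16(H + n + \beta)^4$ and $Q_3 = Q_2^{H!}$;
\item $z - c_i \preceq t^{Q_1} - t$ for $1 \le i \le 5$;
\item $\Int\left((z^{Q_2} - z)/(t^{Q_2} - t),\ t^{Q_2} - t\right)$;
\item $\Int\left(z,\ t^{Q_3} - t\right)$.
\end{enumerate}
Condition (a) is Diophantine by proposition \ref{propExponents}, and the element $z^{Q_2}$ in (c) is defined by lemma \ref{lemSync}. Thus $X$ is Diophantine. We will show that $X = \F[t]$.

Suppose first that $f \in \F[t]$. Choose $Q_1$ so that $\F_{Q_1}$ contains the roots of the five polynomials $z - c_i$. Then (b) holds by example \ref{exmpSupport}. Choose $Q_2$ and $Q_3$ as in (a), with $z \in \F_{Q_2}[t]$. Then $z^{Q_2} - z = z(t^{Q_2}) - z(t)$ is divisible by $t^{Q_2} - t$ in $\F[t]$, so (c) and (d) follow from corollary \ref{corInt}(ii).

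Suppose conversely that $f \in X$. By (b) and lemma \ref{lemHeight}, we have $h(z) \le H$. By (c) and corollary \ref{corInt}(i), the function $z^{Q_2} - z$ vanishes at each unramified place $P$ over $\F_{Q_2}$. So $z$ is regular at such a place, and $z(P) \in \F_{Q_2}$. In view of (a), lemma \ref{lemVertical} shows that $z \in \F_{Q_2}(t)$, with denominator of degree at most $H$.

Every finite pole of $z$ on the $t$-line therefore has degree at most $H$ over $\F_{Q_2}$, and lies in $\F_{Q_3}$. On the other hand, (d) and corollary \ref{corInt}(i) show that over each element of $\F_{Q_3}$ there is a place at which $z$ is regular. Hence $z$ has no finite poles, and $f^p = z - t \in \F_{Q_2}[t]$. As $K/k(t)$ is separable, $f$ lies in $k(t)$. It is then a polynomial whose coefficients are $p$-th roots of elements of $\F_{Q_2}$, so $f \in \F_{Q_2}[t]$. This proves that $X = \F[t]$.

To define $\F_q[t]$, we require in addition that $Q_2$ be a power of $q$, and that (c) also hold with $qQ_2$ in place of $Q_2$. These conditions are again Diophantine, and the choices above show that they can be met when $f \in \F_q[t]$. Conversely, they imply that $z \in \F_{Q_2}[t] \cap \F_{qQ_2}(t) = \F_q[t]$, by a second application of lemma \ref{lemVertical}. Hence $f \in \F_q[t]$.
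\end{proof}

\begin{cor}\label{corDegree}
The relation on pairs $(f,Q)$ given by $f \in \F[t]$ and $\deg f < Q$ is Diophantine.
\end{cor}
\begin{proof}
It says that $f \in \F[t]$ and $t f / t^Q \in \F[t^{-1}]$. Since $h(t^{-1}) = h(t)$, theorem \ref{thmPoly} applies to both rings.
\end{proof}

\section{The Diophantine sets}
In this section $k = \F$. We fix a computable presentation of $K$, and an automorphism $\sigma$ as in the introduction. Every element of $K$ has finite orbit under $\sigma$. Any two choices of $\sigma$ have a common positive power, because $K$ is finitely generated over $\F$. Note that $\F \subset K$ is listable, being the set of roots of the polynomials $T^Q - T$ with $Q > 1$.

\begin{thm}\label{thmMain}
A subset $X \subseteq K^r$ is Diophantine if and only if it is listable and $\sigma^N(X) = X$ for some $N \ge 1$.
\end{thm}
\begin{proof}
A Diophantine set is listed by searching for solutions of its defining equations, and it is preserved by any power of $\sigma$ which fixes their coefficients.

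For the converse, choose a basis $\omega_1,\dots,\omega_n$ of $K$ over $\F(t)$. Replacing $\sigma$ by a power, we may assume that it preserves $X$ and fixes $t$ and the $\omega_i$. Let $\F_q$ be its fixed field in $\F$. The map
\begin{gather*}
\F[t]^n \times (\F[t] - \{0\}) \to K, \qquad (f_1,\dots,f_n,f_0) \mapsto (f_1\omega_1 + \dots + f_n\omega_n)/f_0
\end{gather*}
is surjective, computable and $\sigma$-equivariant, and it takes Diophantine sets to Diophantine sets. We may thus replace $X$ by its preimage under the $r$-th power of this map. After changing $r$, we can therefore assume that $X \subseteq \F[t]^r$.

For $c \in \F$ and $G \in \F_q[t]$, let $[G]_{c,Q} \in \F[t]$ be the remainder of $G$ on division by $(t-c)^Q$. Then
\begin{gather}\label{eqConj}
\sigma([G]_{c,Q}) = [G]_{\sigma(c),Q}.
\end{gather}
If $M$ is the minimal polynomial of $c$ over $\F_q$, the natural map
\begin{gather}\label{eqRemainder}
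\F_q[t]/(M^Q) \to \F_q(c)[t]/((t-c)^Q)
\end{gather}
is injective, because $c$ is a simple root of $M$. Both sides have dimension $Q \deg M$ over $\F_q$, so it is bijective.

Let $Y \subseteq \F_q[t]^{r+2}$ be the set of tuples $(M, t^Q, G_1,\dots,G_r)$ such that $M$ is monic and irreducible over $\F_q$, and
\begin{gather}\label{eqCode}
([G_1]_{c,Q},\dots,[G_r]_{c,Q}) \in X
\end{gather}
for some root $c$ of $M$. By \eqref{eqConj} and the $\sigma$-stability of $X$, the condition \eqref{eqCode} then holds for every root of $M$. The set $Y$ is listable: given a tuple of the right shape, we search $K$ for a root $c$ of $M$, compute the remainders, and wait for them to appear in a listing of $X$. By proposition \ref{propDemeyer}, $Y$ is Diophantine over $\F_q[t]$. By theorem \ref{thmPoly}, it is Diophantine over $K$.

We claim that $(f_1,\dots,f_r) \in K^r$ lies in $X$ if and only if there exist $(M, t^Q, G_1,\dots,G_r) \in Y$ and $c \in \F$ such that
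\begin{enumerate}[(a)]
\item $M/(t-c) \in \F[t]$;
\item $f_i \in \F[t]$ and $\deg f_i < Q$ for all $i$;
\item $(G_i - f_i)/(t-c)^Q \in \F[t]$ for all $i$.
\end{enumerate}
Indeed, these conditions say that $c$ is a root of $M$ and $f_i = [G_i]_{c,Q}$, so they imply membership in $X$. Conversely, given a point of $X$, choose $c$ so that $\F_q(c)$ contains all the coefficients of the $f_i$, and choose $Q$ greater than all their degrees. The surjectivity of \eqref{eqRemainder} then provides the $G_i$.

These conditions are Diophantine, by lemmas \ref{lemConstants} and \ref{lemSync}, theorem \ref{thmPoly} and corollary \ref{corDegree}. Hence so is $X$.
\end{proof}

In particular, for a set which is stable under a power of $\sigma$, listability does not depend on the presentation of $K$.

\begin{cor}\label{corExamples}
The following subsets of $K$ are Diophantine:
\begin{enumerate}[(i)]
\item the ring $\mc{O}_S$ of functions regular outside a nonempty finite set $S$ of places;
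\item the valuation ring of any place;
\item any subfield containing $\F$.
\end{enumerate}
\end{cor}
\begin{proof}
The ring $\mc{O}_S$ is a finitely generated $\F$-algebra, and a subfield containing $\F$ is a finitely generated extension of $\F$. For $P \notin S$, the valuation ring of $P$ consists of the fractions $a/(1+b)$, where $a \in \mc{O}_S$ and $b$ lies in the finitely generated ideal of $P$ in $\mc{O}_S$. Each of these sets is thus listable, and is preserved by any power of $\sigma$ which fixes the relevant generators.
\end{proof}

\begin{exmp}
Let $K = \F(t)$. Theorem \ref{thmMain} shows that the complement of $\F[t]$ is Diophantine, so that $\F[t]$ has a universal definition as well as an existential one. It also shows that the graph of $f \mapsto t^{h(f)}$ is Diophantine, and likewise the graph of composition $(f_1,f_2) \mapsto f_1 \circ f_2$ of non-constant rational functions.
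\end{exmp}

\begin{cor}\label{corUniversal}
For each $r$, there is a Diophantine set $U \subseteq K^2 \times K^r$ such that every Diophantine subset of $K^r$ is a fiber of $U \to K^2$. In particular, the number of existential quantifiers needed to define a Diophantine subset of $K^r$ is bounded in terms of $K$ and $r$.
\end{cor}
\begin{proof}
The map $\sigma$ is computable, since by searching we can express any element of $K$ as a rational function over $\F$ of a fixed finite set of $\sigma$-invariant generators. Let $(W_e)_{e \in \N}$ be an effective enumeration of the listable subsets of $K^{r+1}$, and put
\begin{gather*}
U = \{(t^e, \sigma^j(x)) : e, j \in \N,\ x \in W_e\}.
\end{gather*}
This set is listable. As all $\sigma$-orbits are finite, it is preserved by any power of $\sigma$ which fixes $t$. So it is Diophantine by theorem \ref{thmMain}.

Let $X \subseteq K^r$ be Diophantine, with $\sigma^N(X) = X$. Choose $\theta \in \F$ whose $\sigma$-orbit has exactly $N$ elements, and choose $e$ with $W_e = \{\theta\} \times X$. The fiber of $U$ over $(t^e, \theta)$ is the union of the sets $\sigma^j(X)$ with $N \mid j$, which is $X$.
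\end{proof}

\begin{rem}
As over $\Z$, the description of the Diophantine sets formally implies that Hilbert's tenth problem over $K$ is undecidable: apply theorem \ref{thmMain} to $\{t^e : e \in A\}$, with $A \subseteq \N$ listable but not decidable.
\end{rem}

\begin{rem}
If $k$ is an algebraically closed field which is transcendental over $\F_p$, theorem \ref{thmPoly} defines $\F[t]$ in $k(t)$, but our method does not decide whether $k[t]$ is Diophantine. The argument depends on the fact that every finite subset of $\F$ lies in the zero set of some $t^Q - t$.
\end{rem}

\begin{thebibliography}{DPR61}

\bibitem[CZ07]{CZ07} G.~Cornelissen and K.~Zahidi, \emph{Elliptic divisibility sequences and undecidable problems about rational points}, J. Reine Angew. Math. \textbf{613} (2007), 1--33.

\bibitem[Dem07]{Dem07} J.~Demeyer, \emph{Recursively enumerable sets of polynomials over a finite field are Diophantine}, Invent. Math. \textbf{170} (2007), 655--670.

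\bibitem[DPR61]{DPR61} M.~Davis, H.~Putnam, and J.~Robinson, \emph{The decision problem for exponential diophantine equations}, Ann. of Math. (2) \textbf{74} (1961), 425--436.

\bibitem[ES17]{ES17} K.~Eisentr\"ager and A.~Shlapentokh, \emph{Hilbert's tenth problem over function fields of positive characteristic not containing the algebraic closure of a finite field}, J. Eur. Math. Soc. \textbf{19} (2017), 2103--2138; arXiv:1306.2669.

\bibitem[Exi26]{Exi26} \emph{Existential definability in $\F_p(t)$}, preprint (2026), arXiv:2612.11560.

\bibitem[FJ08]{FJ08} M.~Fried and M.~Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.

\bibitem[GV95]{GV95} G.~van der Geer and M.~van der Vlugt, \emph{On the existence of supersingular curves of given genus}, J. Reine Angew. Math. \textbf{458} (1995), 53--61.

\bibitem[Kol08]{Kol08} J.~Koll\'ar, \emph{Diophantine subsets of function fields of curves}, Algebra Number Theory \textbf{2} (2008), 299--311; arXiv:0708.3451.

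\bibitem[Mat70]{Mat70} Yu.~Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Hilbert's tenth problem over the rational numbers}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem[Pas22]{Pas22} H.~Pasten, \emph{Notes on the DPRM property for listable structures}, J. Symb. Log. \textbf{87} (2022), 273--312; arXiv:2012.14054.

\bibitem[Phe87]{Phe87} T.~Pheidas, \emph{An undecidability result for power series rings of positive characteristic}, Proc. Amer. Math. Soc. \textbf{99} (1987), 364--366.

\bibitem[Phe91]{Phe91} T.~Pheidas, \emph{Hilbert's tenth problem for fields of rational functions over finite fields}, Invent. Math. \textbf{103} (1991), 1--8.

\bibitem[Phe00]{Phe00} T.~Pheidas, \emph{An effort to prove that the existential theory of $\Q$ is undecidable}, in: Hilbert's tenth problem: relations with arithmetic and algebraic geometry, Contemp. Math. \textbf{270}, Amer. Math. Soc., 2000, 237--252.

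\bibitem[PV26]{PV26} H.~Pasten and X.~Vidaux, \emph{Diophantine sets over global function fields}, preprint (2026), arXiv:2611.31218.

\bibitem[Shl07]{Shl07} A.~Shlapentokh, \emph{Hilbert's tenth problem: Diophantine classes and extensions to global fields}, Cambridge University Press, 2007.

\bibitem[Sun26]{Sun26} Z.-W.~Sun, \emph{$\Z$ is diophantine over $\Q$ with 26 unknowns}, preprint (2026), arXiv:2611.14605.

\bibitem[Tat66a]{Tat66} J.~Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. \textbf{2} (1966), 134--144.

\bibitem[Tat66b]{Tat66b} J.~Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki, Exp. 306 (1966).

\bibitem[TS67]{TS67} J.~Tate and I.~R.~Shafarevich, \emph{The rank of elliptic curves}, Dokl. Akad. Nauk SSSR \textbf{175} (1967), 770--773.

\bibitem[Vid94]{Vid94} C.~Videla, \emph{Hilbert's tenth problem for rational function fields in characteristic 2}, Proc. Amer. Math. Soc. \textbf{120} (1994), 249--253.

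\end{thebibliography}
\end{document}
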